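# Positive operators without invariant subspaces, and a counterexample to the Huijsmans–de Pagter problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a positive operator without non-trivial closed invariant subspaces on every separable non-reflexive Banach lattice with order continuous norm, in particular on $\ell^1$, $c_0$ and $L^1[0,1]$. This settles the invariant subspace problem for positive operators in the negative. The same method gives, on every $\ell^p$, a positive contraction with spectrum $\{1\}$ that does not dominate the identity. This answers a question of Huijsmans and de Pagter.

## 1. Introduction

### The invariant subspace problem for positive operators

Does every positive operator on an infinite-dimensional Banach lattice have a non-trivial closed invariant subspace? Abramovich, Aliprantis and Burkinshaw studied this question systematically; see [1, Chapter 10]. For $\ell^1$ it is stated as a problem in [17], and it is recorded as open in [7, 8, 16].

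The answer is known to be affirmative in the following cases:

- on $C(K)$-spaces (M. Krein, see [1]);
- on $\ell^p$, $p<\infty$, if the operator commutes with a non-zero positive operator that is quasinilpotent at a non-zero positive vector [2];
- for tridiagonal operators (Grivaux) and lattice homomorphisms (Gallardo-Gutiérrez, González-Doña and Tradacete) on spaces with an unconditional basis; see [7].

Without positivity there are the counterexamples of Enflo [6] and of Read, on $\ell^1$ and $c_0$ [13, 14]. Very recently counterexamples were found on Hilbert space, by Anthropic, and on reflexive $L^p$-spaces; see [19, 20]. To my knowledge, none of these is known to be positive. Sirotkin [16] modified Read's operator on $\ell^1$ so that its matrix has only one negative entry. Troitsky [17] showed that the modulus of Read's quasinilpotent operator has an eigenvector. Kitover and Wickstead [11] found positive operators without non-trivial closed invariant *sublattices*.

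**Theorem A.** *Every separable non-reflexive Banach lattice with order continuous norm, real or complex, carries a positive operator with no non-trivial closed invariant subspace. So does every $\ell^1$-sum or $c_0$-sum of a sequence of non-zero separable Banach lattices.*

By Krein's theorem, order continuity cannot simply be dropped from the first assertion. Reflexive lattices are not covered.

### The Huijsmans–de Pagter problem

Huijsmans and de Pagter asked whether a positive operator $T$ with $\sigma(T)=\{1\}$ must satisfy $T\ge I$. This is true in finite dimensions, for lattice homomorphisms [15], under growth conditions on the negative powers of $T$ [18], and if $n\|(T-I)^n\|^{1/n}\to0$ [5]. The related cyclicity conjecture was recently proved by Dobrick [4]. Here the answer is negative, even on Hilbert space.

**Theorem B.** *Let $X=\ell^p$ with $1\le p\le\infty$, or $X=c_0$, and let $0<\varepsilon<1$. There is a positive contraction $T$ on $X$ such that $\sigma(T)=\{1\}$, $T-I$ is compact, and the matrix entry $T_{11}$ is less than $\varepsilon$. In particular $T\not\ge I$.*

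### Method

Glück and Krokor [9] make an operator positive by passing to a larger lattice, and determine exactly which spectrum this creates. For their free Banach lattice extension the price is high. Two non-zero eigenvalues of different moduli generate a whole annulus, through approximate eigenvectors built from geometric means. They illustrate this with the geometric eigenvectors of the shift.

Two of our lemmas resemble parts of this picture. Lemma 1 is a positive extension whose price is a single eigenvalue. Lemma 2 uses shifts and geometrically decaying sequences to move generalized eigenvectors through intermediate spectral values. No theorem of [9] is needed.

The finite families of polynomials and corrected projections in Section 4 follow the general pattern of Read's constructions; see also [10]. Dominant eigenvalues and companion matrices are familiar devices from the nonnegative inverse eigenvalue problem; compare [3].

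### Conventions

We work in complex Banach lattices. The real case of Theorem A follows by complexifying an invariant subspace. A subspace is *real* if it is closed under conjugation, and a linear map is *real* if it commutes with conjugation. We write $u\otimes f$ for $x\mapsto f(x)u$, and $J_N$ for the nilpotent $N\times N$ shift matrix.

For a real finite-rank operator $R$ put
$$[R]=\inf\Big\{\sum_i(\|u_i\|+\|f_i\|):\ R=\sum_i u_i\otimes f_i\Big\},$$
where the sums are finite and $u_i,f_i$ are real. This quantity is subadditive. For real $U,V,u,f,t$ we have
$$\|R\|\le[R]^2,\qquad [tR]=|t|^{1/2}[R],\qquad [u\otimes f]\le2(\|u\|\|f\|)^{1/2},$$
$$[URV]\le\max(\|U\|,\|V\|)\,[R].$$

## 2. A positive extension that costs one eigenvalue

For a Banach lattice $Z$, give $Z\oplus\mathbb C$ the product order and any lattice norm that extends the norms of the two summands.

**Lemma 1.** *Let $0<a<r<1$, $K\ge1$ and $\tau>0$. There is $\delta>0$, depending only on these numbers, with the following property. Let $P$ be a positive operator on a Banach lattice $Z$ with $\|P^n\|\le Ka^n$ for all $n\geq 0$, and let $[R]<\delta$. Then there is a real invertible $U$ on $Z\oplus\mathbb C$ with $\|U^{\pm1}-I\|<\tau$ such that*
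$$U\big((P+R)\oplus r\big)U^{-1}$$
*is positive and has distance less than $\tau$ from $P\oplus r$.*

*Proof.* Choose a representation of $R$ witnessing $[R]<\delta$. Put $w=\sum|u_i|$ and $\varphi=\sum|f_i|$. Then $\|w\|,\|\varphi\|<\delta$ and $\pm R\le w\otimes\varphi$. Set
$$B=P+R,\qquad P_1=P+w\otimes\varphi,\qquad b=(a+r)/2.$$
The operator $(b-P)^{-1}$ is positive and has norm at most $K/(b-a)$. For small $\delta$, a Neumann series shows that $G=(b-P_1)^{-1}$ exists, is positive, and has norm at most $2K/(b-a)$. Define
$$u=Gw\ge0,\qquad \psi=\varphi G\ge0,\qquad f=\psi(r-B).$$
From $bu=w+P_1u$ we get $u\ge w$. From $B\le P_1$ we get $f\ge\psi(b-P_1)=\varphi$. The norms of $u,\psi,f$ are $O(\delta)$, with constants depending only on $a,r,K$. So we may assume $f(u)\le r-b$.

Let
$$U=\begin{pmatrix}I&u\\0&1\end{pmatrix}\begin{pmatrix}I&0\\-\psi&1\end{pmatrix}.$$
Multiplying out gives
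$$U(B\oplus r)U^{-1}=\begin{pmatrix}B+u\otimes f&(r-f(u)-B)u\\ f&r-f(u)\end{pmatrix}.$$
The bottom entries are positive. So are the top entries, because
$$B+u\otimes f\ge P+R+w\otimes\varphi\ge0,\qquad (r-f(u)-B)u\ge(b-P_1)u=w.$$
The norm assertions hold once $\delta$ is small enough. ∎

## 3. Moving generalized eigenvectors

### The setting

In Sections 3 and 4, $E$ is a separable Banach lattice with the following structure, where $\mathfrak s$ is $\ell^1$ or $c_0$.

- **(H1)** There are pairwise disjoint band projections $\Pi_i$, $i\in\mathbb N$, with $\sum_i\Pi_ix=x$ for all $x$.
- **(H2)** There are positive unit vectors $e_i\in\Pi_iE$ equivalent to the unit vector basis of $\mathfrak s$. There are positive functionals $e_i^*=e_i^*\Pi_i$ with $e_i^*(e_i)=1$ and $(e_i^*(x))_i\in\mathfrak s$ for all $x$.

The reader may keep $E=\ell^1$ in mind. The sums in Theorem A clearly have this structure.

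So does a separable non-reflexive lattice with order continuous norm. By Lozanovsky's theorem [12, §2.4], every non-reflexive Banach lattice contains disjoint positive unit vectors $e_i$ equivalent to the basis of $\ell^1$ or $c_0$. For $i\ge2$ let $\Pi_i$ project onto the band generated by $e_i$. Let $\Pi_1$ project onto the disjoint complement of these bands. Order continuity gives (H1). In the $c_0$ case, obtain $e_i^*$ by composing a positive norming functional of $e_i$ with $\Pi_i$. In the $\ell^1$ case, let $\varphi$ be the modulus of a real functional equal to $1$ on every $e_i$, and put $e_i^*=\varphi\Pi_i/\varphi(e_i)$.

For $\Gamma\subset\mathbb N$ let $\Pi_\Gamma=\sum_{i\in\Gamma}\Pi_i$, a contractive band projection. An operator $X$ is *supported on $\Gamma$* if $X=\Pi_\Gamma X\Pi_\Gamma$.

Fix $\kappa\ge1$ bounding the norms of the natural maps $E\to\mathfrak s$ and $\mathfrak s\to E$, and the product of these norms. Composing with these maps turns an operator $M$ on $\mathfrak s$ into an operator $\widehat M$ on $E$. A matrix on a subset of the coordinates is first extended by zero. The map $M\mapsto\widehat M$ is multiplicative, preserves positivity, and satisfies $\|\widehat M\|\le\kappa\|M\|$.

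A *$(\rho,\eta)$-matrix* is, up to a permutation of coordinates, a finite direct sum of blocks $\mu I+\eta J_N$ with $\mu\in[0,\rho]$. It is positive. On $\mathfrak s$ it has norm at most $\rho+\eta$ and lies within $\eta$ of its diagonal.

**Lemma 2.** *Let $\mathbb N\setminus\Gamma$ be infinite, and let $F\subset\Pi_\Gamma E$ be a finite-dimensional real subspace. Let $A$ be a real operator on $F$ with $\sigma(A)\subset[0,\rho]$, and let $O\subset F$ be a real invariant subspace. Let $h\neq0$ be a polynomial with $h(0)=0$, and let $\eta,\delta>0$.*

*Then there are a space $W$ spanned by finitely many $e_i$ with $i\notin\Gamma$, a $(\rho,\eta)$-matrix $C$ on $W$, and a real operator $A'$ on $F'=F\oplus W$ with the following properties.*

*(a) $[A'-A\oplus C]<\delta$ and $\sigma(A')\subset[0,\rho]$.*

*(b) Suppose the $F$-component $y_F$ of $y\in F'$ satisfies $\operatorname{dist}(y_F,O)>\delta\|y\|$. Then for all $u\in O$ and $\beta>0$ there is a polynomial $q$ divisible by $h$ with*
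$$\sup_{[0,1]}|q|<\beta,\qquad\|q(A')y-u\|\le\delta\|u\|.$$

*Proof.* We enlarge the space repeatedly by new vectors $e_i$, and write $B$ for the current operator, starting with $B=A$. Functionals are extended by zero on new vectors. This preserves their norms, since band projections are contractive.

*Step 1: vectors.* Let $v$ be a real generalized eigenvector of $B$ for $\lambda\in[0,\rho]$. Let $\mu\in[0,\rho]$ satisfy $|\lambda-\mu|<\eta$. Then
$$v_N=\eta^{-N}(B-\mu)^Nv\longrightarrow0.$$
Given $t>0$, adjoin new basis vectors $w_0,\dots,w_{N-1}$ and extend $B$ by
$$(B-\mu)w_j=\eta w_{j+1}\quad(j<N-1),\qquad(B-\mu)w_{N-1}=(\eta/t)v_N.$$
Then $(B-\mu)^N(v-tw_0)=0$. So $v$ is within $t$ of a generalized eigenvector for $\mu$.

The new operator is block triangular. It differs from the direct sum of the old operator and $\mu I+\eta J_N$ by a rank-one operator, whose $[\,\cdot\,]$-value tends to $0$ as $N\to\infty$. If $v$ lies in an invariant subspace, that subspace together with the $w_j$ spans an invariant subspace.

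Finitely many such moves lead from $\lambda$ to $0$. Apply them, with small $t$, to a real basis of $O$ consisting of generalized eigenvectors. Let $V$ be the generalized kernel of $B$ inside the span of $O$ and the new vectors. We can arrange that
$$\operatorname{dist}(u,V)\le\delta\|u\|\qquad(u\in O).\tag{1}$$

Write $h=z^Mh_1$ with $h_1(0)\ne0$. Adjoin $M$ further basis vectors on which $B=0$, and let $V^+$ be their span together with $V$. Let $O_1$ be the span of $O$ and all vectors adjoined so far. Then $V\subset V^+\subset O_1$ are real invariant subspaces.

*Step 2: functionals.* Let $\varphi$ be a real functional that vanishes on $O_1$ and satisfies $\varphi(B-\lambda)^m=0$ for some $m$. With $\mu$ as above, $\varphi_N=\eta^{-N}\varphi(B-\mu)^N\to0$.

Adjoin $N$ new basis vectors, with coordinate functionals $w_j^*$. Define the new $B$ as follows. The old component of $By$ is the old operator applied to the old component of $y$. The new components are given by
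$$w_j^*(B-\mu)=\eta w_{j+1}^*\quad(j<N-1),\qquad w_{N-1}^*(B-\mu)=(\eta/t)\varphi_N.$$
Then $(\varphi-tw_0^*)(B-\mu)^N=0$, and $\varphi-tw_0^*$ vanishes on $O_1$. Again the extension is block triangular, with an arbitrarily small rank-one coupling. Old generalized eigenfunctionals remain generalized eigenfunctionals. Since $\varphi_N$ vanishes on $O_1$, the operator is unchanged on $O_1$.

At the end of Step 1, the annihilator $O_1^\perp$ has a real basis of generalized eigenfunctionals. Move each of them to the eigenvalue $0$, and call the resulting space $F'$. By linearity we can arrange that every $\varphi$ in that annihilator has an approximant $\varphi'$ on $F'$ with
$$\|\varphi'-\varphi\|\le\delta\|\varphi\|,\qquad\varphi'|_{O_1}=0,\qquad\varphi'B^n=0\ \text{ for large }n.\tag{2}$$
Take all the lengths $N$ so large that $[B-A\oplus C]<\delta/2$, where $C$ is the direct sum of the added blocks. Triangularity gives $\sigma(B)\subset[0,\rho]$.

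*Step 3: one Jordan block at zero.* Write $F'=X_0\oplus X_1$, where $X_0$ is the generalized kernel of $B$ and $X_1$ is the sum of the other generalized eigenspaces. Choose a real basis of $X_0$ in which $B$ is strictly upper triangular and $V,V^+$ are spanned by initial segments.

Perturb the superdiagonal entries slightly so that all are non-zero, and leave $B|_{X_1}$ unchanged. This gives a real $A'$ satisfying (a). Now $A'|_{X_0}$ is similar to a single nilpotent Jordan block. Its invariant subspaces are exactly the spans of initial segments, and $(A')^MV^+=V$.

*Step 4: proof of (b).* By Hahn–Banach there is a norm-one functional $\varphi$ on $F$ that vanishes on $O$ and satisfies $|\varphi(y_F)|>\delta\|y\|$. Its extension by zero vanishes on $O_1$. By (2), $\varphi'(y)\ne0$, while $\varphi'$ vanishes on $V^+\oplus X_1$. Hence the $X_0$-component of $y$ is not in $V^+$.

Let $\chi$ be the characteristic polynomial of $A'|_{X_1}$. The operator $(h_1\chi)(A')$ kills $X_1$, is invertible on $X_0$, and maps $V^+$ onto itself. So $y_0=(h_1\chi)(A')y$ lies in $X_0\setminus V^+$, and its cyclic subspace contains $V^+$.

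By (1), choose $v\in V$ with $\|v-u\|\le\delta\|u\|$. Since $V=(A')^MV^+$, there is a polynomial $p$ divisible by $z^M$ with $p(A')y_0=v$. Put $d=\dim X_0$. For every polynomial $s$, the polynomial
$$q=h_1\chi\cdot(p-z^{M+d}s)$$
is divisible by $h$ and satisfies $q(A')y=v$. By Stone–Weierstrass, $z^{M+d}\mathbb C[z]$ is dense in $\{g\in C[0,1]:g(0)=0\}$. Since $p(0)=0$, we can choose $s$ with $\sup_{[0,1]}|q|<\beta$. ∎

## 4. Proof of Theorem A

We build a convergent sequence of operators, each similar to a positive operator, in such a way that the similarities converge too.

### 4.1 Coordinates and towers

Every separable Banach space has a biorthogonal system whose vectors span a dense subspace and whose functionals separate points (Markushevich's theorem). Choose a real such system in each space $\Pi_iE\cap\ker e_i^*$. Extend its functionals to $E$ by composing with $\Pi_i-e_i\otimes e_i^*$. List all these pairs as $(y_n,y_n^*)$. Together with the $(e_i,e_i^*)$, they form such a system for $E$. If $E=\ell^1$ or $c_0$, there are no $y_n$.

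A *tower* with label $l$ is a sequence of disjoint subsets of $\mathbb N$, indexed by $j\ge l$, all of the same finite size $d_l$. We call the $j$-th set *floor $(l,j)$*. Let $H_l=\mathbb C^{d_l}$ with the norm of $\mathfrak s$. Let $a_{l,j}:H_l\to E$ and $a_{l,j}^*:E\to H_l$ be the maps given by the $e_i$ and $e_i^*$ of that floor. Define
$$\iota_{l,j}=a_{l,j},\qquad\pi_{l,j}=a_{l,j}^*\qquad\text{if }\mathfrak s=\ell^1,$$
$$\iota_{l,j}=a_{l,l}+\dots+a_{l,j},\qquad\pi_{l,j}=a_{l,j}^*-a_{l,j+1}^*\qquad\text{if }\mathfrak s=c_0.$$
In both cases $\|\iota_{l,j}\|\le\kappa$, and $\pi_{l,i}\iota_{l,j}$ is $I$ for $i=j$ and $0$ otherwise. Moreover, $\sum_j\pi_{l,j}x$ converges for every $x$. This is where non-reflexivity is used. For every matrix $M$ on $H_l$,
$$\sum_{j\ge l}\iota_{l,j}M\pi_{l,j}=\sum_{j\ge l}a_{l,j}Ma_{l,j}^*\tag{3}$$
with strong convergence. In the $c_0$ case this follows by summation by parts.

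### 4.2 Configurations

A *configuration* consists of the following data.

1. A set $\Gamma\subset\mathbb N$ of *active* indices with infinite complement. The other indices are *fresh*.
2. Finitely many disjoint towers inside $\Gamma$. In each, finitely many initial floors are marked *used*.
3. A finite set of *loose* vectors. It consists of all $e_i$ with $i\in\Gamma$ outside the towers, and of some $y_n\in\Pi_\Gamma E$.
4. A real operator $A$ with spectrum in $[0,1)$ on the space $F$ spanned by the loose vectors and the spaces $\iota_{l,j}H_l$ of the used floors.
5. For each tower, a real matrix $C_l$ on $H_l$ with spectrum in $[0,1)$, and a real map $\Psi_l:H_l\to F$.

Put $\theta_{l,j}=\iota_{l,j}-\Psi_l$, and define bounded operators supported on $\Gamma$ by
$$Q^0=\sum_{b\text{ loose}}b\otimes b^*+\sum_{\text{used}}\iota_{l,j}\pi_{l,j},\qquad Q=Q^0+\sum_{\text{unused}}\Psi_l\pi_{l,j},$$
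$$T=AQ+\sum_{\text{unused}}\theta_{l,j}C_l\pi_{l,j}.$$
Both $Q^0$ and $Q$ are projections onto $F$. For unused floors, biorthogonality gives $\pi_{l,j}Q=0$ and $Q\theta_{l,j}=0$. It also shows that $\pi_{l,j}\theta_{l',j'}$ is $I$ for equal unused floors and $0$ for distinct ones. Hence every polynomial with $q(0)=0$ satisfies
$$q(T)=q(A)Q+\sum_{\text{unused}}\theta_{l,j}\,q(C_l)\,\pi_{l,j}.\tag{4}$$
In particular, $\sigma(T)\subset\{0\}\cup\sigma(A)\cup\bigcup_l\sigma(C_l)$.

Along with the configuration we maintain a real invertible operator $S$ such that
$$S-I\text{ is supported on }\Gamma,\qquad STS^{-1}\ge0.\tag{5}$$
We start with the empty configuration, $T=0$ and $S=I$.

### 4.3 The construction

The construction proceeds in rounds $L=1,2,\dots$. Round $L$ consists of bookkeeping, building tower $L$, and then the tests
$$(L,L),\ (L-1,L),\ \dots,\ (1,L),$$
in this order. Each building or test is called a *step*. Before each step we may prescribe a tolerance $t>0$. The step will change $T$ by
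$$\widehat D+(\text{an operator of norm at most }t),\tag{6}$$
where $D$ is diagonal, has entries in $[0,1]$, and is supported on the indices activated in that step.

**Bookkeeping.** If the index $L$ is fresh, activate it and make $e_L$ loose. Make loose all $y_n\in\Pi_\Gamma E$ with $n\le L$. Extend $A$ by zero on the new loose vectors. This does not change $T$.

**Building tower $L$.** Denote the current space $F$ by $F_L$, and put $d_L=\dim F_L$. Activate a tower of fresh indices, leaving infinitely many indices fresh. All its floors are unused.

Choose $\rho<1$ with $\sigma(A)\subset[0,\rho]$, and $0<\eta\le t/\kappa$. The Jordan form gives a $(\rho,\eta)$-matrix $C_L$ and a real isomorphism $\Psi_L:H_L\to F_L$ with $A\Psi_L=\Psi_LC_L$. Multiply $\Psi_L$ by a large scalar so that
$$\|\iota_{L,j}\Psi_L^{-1}\|\le1/L\qquad(j\ge L).\tag{7}$$
The maps $C_L$ and $\Psi_L$ are never changed again.

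The operator $T$ changes by
$$\sum_j\big(A\Psi_L+\theta_{L,j}C_L\big)\pi_{L,j}=\sum_j\iota_{L,j}C_L\pi_{L,j}=\sum_ja_{L,j}C_La_{L,j}^*.$$
This has the form (6). It is positive and supported on previously fresh indices, so (5) holds with the same $S$.

Finally, choose $\gamma_L>0$ with
$$\gamma_L\Big(1+\sum_{l\le L}\|\Psi_l\|\,\|\pi_{l,L}\|\Big)\le2^{-L}.\tag{8}$$

**Test $(k,L)$.** Let $Q=Q_{k,L}$ and $Q^0=Q^0_{k,L}$ be the projections just before this test. Mark floor $(k,L)$ as used, and put $O=\theta_{k,L}H_k$. The space and projection become
$$F^+=F\oplus O,\qquad Q^+=Q+\theta_{k,L}\pi_{k,L}.$$
Extend $A$ to $A^+$ by $A^+\theta_{k,L}=\theta_{k,L}C_k$. Then $O$ is invariant and $T$ is unchanged. Since $QQ^+=Q$ and $Q$ vanishes on $O$,
$$\|Qx\|\le\|Q\|\operatorname{dist}(Q^+x,O)\qquad(x\in E).\tag{9}$$

Choose $\rho<1$ such that $[0,\rho]$ contains the spectra of $A^+$ and of all $C_l$. Choose $\eta>0$ with $\kappa\eta\le t/2$ and $a:=\rho+\eta<1$. Put
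$$r=\frac{1+a}2,\qquad K_0=\|Q^+\|+\kappa,\qquad h(z)=z(z-r)\prod_{l\le L}\det(z-C_l).$$
Apply Lemma 2 to $F^+,A^+,O,h$, with a number $\delta$ satisfying
$$\delta\le\frac1{2k},\qquad\delta K_0\|Q\|<\gamma_L,\qquad K_0\delta^2\le\frac t2,\tag{10}$$
and one further smallness condition given below. We obtain $W,C,A'$. Write $R=A'-A^+\oplus C$.

Let $Q'$ be $Q^+$ plus the coordinate projection onto $W$, so that $\|Q'\|\le K_0$. Take one more fresh index $p$. Activate $p$ and the indices of $W$, make the corresponding $e_i$ loose, and take $A'\oplus r$ as the new finite-dimensional operator. Then
$$T_{\rm new}=T+\widehat C+RQ'+r\,e_p\otimes e_p^*,$$
so (6) holds.

To restore (5), note that
$$ST_{\rm new}S^{-1}=P+SRQ'S^{-1}+r\,e_p\otimes e_p^*,\qquad P:=STS^{-1}+\widehat C\ge0.$$
The two summands of $P$ have disjoint supports, and the spectral radius of $T$ is less than $a$. Hence
$$\|P^n\|\le\|ST^nS^{-1}\|+\kappa a^n\le Ka^n,$$
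where $K$ is independent of $\delta$, $W$ and $C$. Also,
$$[SRQ'S^{-1}]\le\max(\|S\|,K_0\|S^{-1}\|)\,\delta.$$
Thus, for any prescribed $\tau$, Lemma 1 applies if $\delta$ was chosen small enough. We apply it on $Z\oplus\mathbb Ce_p$, where $Z$ is the band of all active indices other than $p$. This sublattice is the range of a positive projection of norm at most $1+\kappa$, namely the band projection onto $Z$ plus $e_p\otimes e_p^*$. The operator $ST_{\rm new}S^{-1}$ vanishes on the kernel of this projection. Extend $U$ by the identity on that kernel. Then $S_{\rm new}=US$ satisfies (5).

If this is the $n$-th step, we take $\tau$ so small that
$$\|S_{\rm new}^{\pm1}-S^{\pm1}\|\le2^{-n}.\tag{11}$$

**Claim.** *There is a finite set $\mathcal P_{k,L}$ of polynomials $q$ with $q(0)=0$ and $\sup_{[0,1]}|q|<1/(\kappa k)$ that has the following property. If*
$$\|x\|\le1,\qquad\|Q_{k,L}x\|\ge\gamma_L,\qquad f\in F_k,\qquad\|f\|\le1,\tag{12}$$
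*then $\|q(T_{\rm new})x-f\|<3/k$ for some $q\in\mathcal P_{k,L}$.*

*Proof.* By (9), $Q'x$ belongs to the compact set
$$\mathcal K=\{y\in F^+\oplus W:\ \|y\|\le K_0,\ \operatorname{dist}(y_{F^+},O)\ge\gamma_L/\|Q\|\}.$$
By (10), Lemma 2(b) applies to every $y\in\mathcal K$. For $f$ in the unit ball of $F_k$, put
$$u=-\theta_{k,L}\Psi_k^{-1}f=f-\iota_{k,L}\Psi_k^{-1}f\in O.$$
By (7), $\|u-f\|\le1/k$ and $\|u\|\le2$. So there is a polynomial $q$ divisible by $h$, with the required bound on $[0,1]$, such that $\|q(A')y-f\|\le2/k$.

The same $q$ gives an error less than $3/k$ on a neighbourhood of $(y,f)$. By compactness, finitely many polynomials suffice. Since $h$ divides each of them, (4) gives $q(T_{\rm new})=q(A')Q'$. ∎

### 4.4 The limit

Let $T_n,S_n$ be the operators after step $n$. Let $t_n$ and $D_n$ be the tolerance and the diagonal of that step. We require $t_1\le1/2$ and $t_{n+1}\le t_n/2$.

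The $D_n$ have disjoint supports, so (6) shows that $T_n$ converges strongly to an operator $T_\infty$. By (11), $S_n$ and $S_n^{-1}$ converge in norm to mutually inverse operators. By (5),
$$S_\infty T_\infty S_\infty^{-1}\ge0.$$
It remains to choose the tolerances so that $T_\infty$ has no non-trivial closed invariant subspace.

Put $D_{>n}=\sum_{m>n}D_m$ and $X_n=T_n+\widehat D_{>n}$. Then $X_n$ and $T_\infty$ have norm at most $\kappa+1$, and $\|T_\infty-X_n\|\le2t_{n+1}$.

Suppose step $n$ is the test $(k,L)$, and let $q\in\mathcal P_{k,L}$. The two summands of $X_n$ have disjoint supports and $q(0)=0$. Therefore, whatever the later diagonals are,
$$\|q(X_n)-q(T_n)\|=\|q(\widehat D_{>n})\|\le\kappa\sup_{[0,1]}|q|<1/k.$$
Polynomials are uniformly continuous on bounded sets of operators. So we can prescribe $t_{n+1}$ small enough to guarantee $\|q(T_\infty)-q(X_n)\|<1/k$ for all $q\in\mathcal P_{k,L}$. With these choices the Claim gives
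$$\text{(12) implies }\ \|q(T_\infty)x-f\|<5/k\ \text{ for some polynomial }q.\tag{13}$$

### 4.5 Every non-zero vector passes a test

**Lemma 3.** *Fix $k$ and $x\in E$. If $\|Q_{k,L}x\|<\gamma_L$ for all $L\ge k$, then $x=0$.*

*Proof.* Let $k<l\le L$. By the order of the tests, floor $(l,L)$ is already used when test $(k,L)$ begins. Hence $\pi_{l,L}Q^0_{k,L}=\pi_{l,L}$. The ranges of $\Psi_1,\dots,\Psi_L$ lie in $F_L$, on which $\pi_{l,L}$ vanishes. It follows that
$$\pi_{l,L}Q_{k,L}=\pi_{l,L}.$$
The hypothesis and (8) now give
$$\sum_{k<l\le L}\|\Psi_l\pi_{l,L}x\|\le2^{-L}\qquad(L\ge k).\tag{14}$$
Listing the floors that are unused before test $(k,L)$, we have
$$Q_{k,L}x-Q^0_{k,L}x=\sum_{l\le k}\Psi_l\sum_{j\ge L}\pi_{l,j}x+\sum_{k<l\le L}\ \sum_{j>L}\Psi_l\pi_{l,j}x.$$
The first term tends to $0$ as $L\to\infty$, since it consists of the tails of $k$ fixed convergent series. By (14), the second has norm at most $\sum_{j>L}2^{-j}$. Since $Q_{k,L}x\to0$, we conclude that $Q^0_{k,L}x\to0$.

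If $b$ is eventually loose, then $b^*Q^0_{k,L}=b^*$ for large $L$, so $b^*(x)=0$. Every floor is eventually used, so in the same way $\pi_{l,j}x=0$ for all $l,j$. By (3) with $M=I$, we get $e_i^*(x)=0$ for all $i$ in a tower. Every other $e_i$, and every $y_n$, is eventually loose. Thus all functionals of our biorthogonal system vanish at $x$, and $x=0$. ∎

Let $Y\ne\{0\}$ be a closed $T_\infty$-invariant subspace, and take a unit vector $x\in Y$. By Lemma 3 and (13),
$$\operatorname{dist}(f,Y)\le5\|f\|/k\qquad\text{for all }k\text{ and all }f\in F_k.$$
The spaces $F_k$ increase, so $Y$ contains their union. This union contains all $e_i$ and all $y_n$, so $Y=E$. Hence the positive operator $S_\infty T_\infty S_\infty^{-1}$ has no non-trivial closed invariant subspace. This proves Theorem A. ∎

## 5. Proof of Theorem B

All finite-dimensional spaces now carry the $\ell^p$-norm, with $p=\infty$ if $X=c_0$. We write $D(\mu,\eta)$ for the open disc with centre $\mu$ and radius $\eta$.

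**Lemma 4.** *Let $\mu\in\mathbb R$, and let $A$ be a real $d\times d$ matrix with $\sigma(A)\subset D(\mu,\eta)$. For all $\beta,\delta>0$ there are $N$ and a real matrix $B$ with*
$$\sigma(B)\subset D(\mu,\beta),\qquad[B-A\oplus(\mu I+\eta J_N)]<\delta.$$

*Proof.* By an affine change we may assume $\mu=0$ and $\eta=1$. After an arbitrarily small real perturbation, $A$ has distinct eigenvalues. It is then similar, through a real matrix $V$, to its companion matrix. Conjugation by $V\oplus I_N$ changes $[\,\cdot\,]$ by a factor bounded independently of $N$. So we may assume that $A$ has first row $(-a_1,\dots,-a_d)$, ones on the subdiagonal, and zeros elsewhere. Then
$$\chi(z):=\det(I-zA)=1+a_1z+\dots+a_dz^d.$$

This polynomial has no zeros in some disc about $0$ of radius greater than $1$. There $\chi=e^g$, where $g(0)=0$ and $g$ has real Taylor coefficients. Fix $0<t<1$. Approximate $g$ by a Taylor polynomial $g_1$. Then approximate the zero-free entire function $e^{g_1}$ by one of its Taylor polynomials. Using Cauchy's estimates on a circle of radius greater than $1$, we obtain a real polynomial
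$$\widetilde\chi(z)=1+b_1z+\dots+b_{d+N}z^{d+N},\qquad N\ge1,$$
which has no zeros in $|z|\le1/\beta$ and satisfies $\sum_k|b_k-a_k|\le t^2$. Here $a_k=0$ for $k>d$.

Form the companion matrix with first row $(-b_1,\dots,-b_{d+N})$. Its non-zero eigenvalues are the reciprocals of the zeros of $\widetilde\chi$, so its spectrum lies in $D(0,\beta)$. Conjugate it by $I_d\oplus tI_N$ to obtain $B$.

The difference $B-A\oplus J_N$ consists of the entry $t$ in position $(d+1,d)$ and a first row of $\ell^1$-norm at most $t$. Thus $[B-A\oplus J_N]\le4\sqrt t$, which is less than $\delta$ for small $t$. ∎

Put $\alpha_n=\frac12(\frac23)^n$ and $\Omega_n=D(1-\alpha_n,\alpha_n)$ for $n\ge0$. We construct positive matrices $P_n$ of increasing size with
$$\|P_n\|<1,\qquad\sigma(P_n)\subset\Omega_n.$$
Start with the $1\times1$ matrix $P_0=(\varepsilon/2)$.

Given $P_n$, put $\mu=1-\alpha_n$ and choose $0<\eta<\alpha_n$ with $\sigma(P_n)\subset D(\mu,\eta)$. Set
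$$a=\max(\|P_n\|,\mu+\eta)<1,\qquad r=\frac{1+a}2,\qquad\tau_n=\min(1-r,\,2^{-n-2}\varepsilon).$$
Take $\delta$ from Lemma 1 for these numbers and $K=1$. Then take $N$ and $B$ from Lemma 4, applied to $A=P_n$ with $\beta=\alpha_n/3$.

The matrix $P=P_n\oplus(\mu I+\eta J_N)$ is positive and has norm at most $a$. So Lemma 1 gives a positive matrix $P_{n+1}$, similar to $B\oplus r$, with
$$\|P_{n+1}-P\oplus r\|<\tau_n.\tag{15}$$
Hence $\|P_{n+1}\|<r+\tau_n\le1$. Since $\mu<r<1$, we also have
$$\sigma(P_{n+1})\subset D(\mu,\alpha_n/3)\cup\{r\}\subset\Omega_{n+1}.$$
This completes the induction.

Let $T_n=P_n\oplus I$ on $X$. By (15), $\|T_{n+1}-T_n\|\le2\alpha_n+\tau_n$. Thus $T_n$ converges in norm to a positive contraction $T$. Each $T_n-I$ has finite rank, so $T-I$ is compact and $1\in\sigma(T)$. Again by (15),
$$T_{11}<\varepsilon/2+\sum_n\tau_n\le\varepsilon.$$

Suppose $\lambda\in\sigma(T)\setminus\{1\}$. Then $\lambda$ is isolated in $\sigma(T)$, because $T-I$ is compact. The Riesz projections of $T_n$ over a small circle around $\lambda$ converge in norm to the non-zero Riesz projection of $T$. But they vanish for large $n$, since $\sigma(T_n)\subset D(1,2\alpha_n)$. This contradiction shows that $\sigma(T)=\{1\}$. ∎
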